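\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\db}{\bar{\partial}}

\begin{document}

\title[Closed leaves and Ahlfors finiteness]{Closed leaves and the Ahlfors finiteness theorem for singular holomorphic foliations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a codimension one holomorphic foliation of a compact complex manifold has a meromorphic first integral on any connected open set in which a set of leaves of positive measure is closed. This applies to the foliations with algebraic limit set, whatever their singularities. We also extend the finiteness theorem of Ahlfors and the recurrence theorem of Sullivan to all codimension one singular foliations of compact complex manifolds.
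\end{abstract}

\maketitle

A classical problem about holomorphic foliations is to recover a first integral from the behaviour of the leaves. By the theorem of Darboux and Jouanolou \cite{Jou}, extended by Ghys \cite{Ghys} to compact complex manifolds, infinitely many invariant compact hypersurfaces force a meromorphic first integral. If the leaves are only closed \emph{in the complement of a curve}, one meets the problem of the \emph{foliations with algebraic limit set} of Camacho, Lins Neto and Sad \cite{CLS}. The answers known to us require hypotheses on the singularities or on the holonomy \cite{CLS,CS,Sca}, or on the conformal type of the leaves or of their ends \cite{Suz1,Bru}. The purpose of this article is to construct the first integral with no such hypothesis, in any dimension, and then to describe the largest open set on which this can be done.

There are three difficulties:
\begin{enumerate}
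\item the \emph{local statement is false} \cite{Suz2}. For instance, the absolutely dicritical germs of cusp type have closed leaves. They have a meromorphic first integral only if their transversal structure $\sigma$ satisfies $R_1\circ\sigma=R_2$ for some non constant rational functions, which fails for $\sigma(z)=e^z-1$ \cite{Gen}.
\item a transcendental leaf has \emph{no cohomology class}, so Jouanolou's argument does not apply to it.
\item for general singularities, the holonomy pseudogroup cannot be assumed to be \emph{compactly generated}.
\end{enumerate}

\bigskip

Let $X$ be a compact connected complex manifold of dimension $n\geq2$. Let $\F$ be a codimension one foliation, given by an integrable form $\omega\in H^0(X,\Omega^1_X\otimes N)$, where $N$ is a line bundle and the zero set $S$ of $\omega$ has codimension at least $2$. The leaves are taken in $X^*=X\setminus S$. A leaf $L$ is said to be \emph{closed in} an open set $V$ if $L\cap V$ is closed in $V\setminus S$. The \emph{domain of discontinuity} $\Omega$ is the set of points of $X^*$ having a neighborhood in which all the leaves are closed. Its complement $\Lambda=X^*\setminus\Omega$ is the \emph{limit set} of \cite{CLS}, deprived of the singular points. Our first result is the following.

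\begin{thm}\label{thm:closed}
Let $V$ be a connected open subset of $X$. Suppose that the union of the leaves which meet $V$ and are closed in $V$ is not of Lebesgue measure zero. Then $\F$ has a non constant meromorphic first integral on $V$, and every leaf is closed in $V$.
\end{thm}

In particular, a foliation of $\PP^2$ whose limit set lies in an algebraic curve $D$ has a meromorphic first integral on $\PP^2\setminus D$. The two other results are the counterparts of the theorems of Ahlfors and Bers \cite{Ahl,Bers} and of Sullivan \cite{Sul} on finitely generated Kleinian groups. For $k\geq1$, we set
\[
d_k=h^1(X,N^k)+h^0(X,\Omega^2_X\otimes N^{k+1}).
\]

\begin{thm}\label{thm:finite}
The set $\Omega$ has finitely many connected components, at most $\max(1,d_{84})$. Each component $U$ carries a surjective holomorphic first integral $h:U\to B$, where $B$ is a compact Riemann surface minus finitely many points. The map $h$ has finitely many critical values, and almost every fiber of $h$ is a single leaf.
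\end{thm}

\begin{thm}\label{thm:rec}
Let $A\subset\Lambda$ be a Borel subset of a transversal disc. Then the leaf through almost every point of $A$ meets $A$ infinitely many times.
\end{thm}

\bigskip

The closest earlier work is that of Ghys, G\'omez-Mont and Saludes \cite{GGS}. They carried the methods of Ahlfors and Sullivan to \emph{regular} transversely holomorphic foliations of compact manifolds, and proved that the leaf space of a wandering Fatou component is of finite type. Their theory covers hyperbolic singularities, and Haefliger \cite{Hae} extended it to compactly generated pseudogroups. Asuke \cite{Asu} defined a Fatou set for arbitrary singular foliations. The Fatou sets of the Jouanolou foliations are described in \cite{AD,Geh}.

We take from \cite{GGS} the idea of solving the $\db$-equation for invariant Beltrami differentials, from \cite{Ghys} the use of two finite dimensional spaces of obstructions, and from \cite{Bers} the use of higher weights. In \cite{GGS} the solutions are integrated to flows of the manifold. Here the singularities are handled in another way: we attach a current to a single leaf, and we produce \emph{meromorphic} solutions.

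\section{Basic sections of the normal bundle.}

We fix Hermitian metrics on $X$ and $N$. The letter $C$ denotes various constants.

\subsection{Flow boxes.}

A \emph{flow box} is a chart $(u,y)$ of $X^*$ onto the product of the disc $\{|u|<1\}$ and a polydisc, in which $\omega=du\otimes e$ for a frame $e$ of $N$. We require the chart to extend to a neighborhood of the closed product. Under a change of box, and more generally under a holonomy map, $e$ transforms like $\partial/\partial u$. A distribution section of $N^k$ is \emph{basic} if it is written $f(u)e^k$ in every flow box. Its coefficients then satisfy $f\circ\gamma=(\gamma')^kf$ for every holonomy map $\gamma$.

Countably many holonomy maps provide all the holonomy germs between two transversal discs. Thus only countably many leaves have non trivial holonomy, and the saturation of a null set is null. Moreover, a non empty countable closed subset of a disc has an isolated point, and holonomy carries this property along a leaf. Hence $L$ is closed in $V$ if and only if each point of $V\setminus S$ lies in a flow box containing finitely many plaques of $L$. In particular $\Omega$ is open and saturated, and all the leaves are closed in $\Omega$.

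\begin{lem}\label{lem:T}
There are finitely many flow boxes such that every leaf meets the part $\{|u|<1/2\}$ of one of them.
\end{lem}

\begin{proof}
Near a point of $S$, choose coordinates $(w,z)\in\C^2\times\C^{n-2}$ and closed balls $D$, $D'$ such that $S$ does not meet $\partial D\times D'$. Let $L$ be the leaf of a regular point $(w_0,z_0)$ of $D\times D'$. The slice $D\times\{z_0\}$ meets $S$ in a finite set. Let $g(w)$ be a polynomial which vanishes on this set but not at $w_0$.

The function $\log|g|+|w|^2$ attains its maximum on $\overline L\cap(D\times\{z_0\})$ at a point $q\notin S$. The plaque of $q$ lies in $\overline L$ and cuts the slice along an analytic set of positive dimension. Since the function is strictly plurisubharmonic near $q$, the point $q$ is on the boundary of the slice. Thus $\overline L$ meets $\partial D\times D'$.

Covering $S$ by the interiors of finitely many such products, we get a compact subset of $X^*$ which meets the closure of every leaf. It remains to cover it by half boxes.
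\end{proof}

We denote by $T$ the disjoint union of the transversal discs $\{|u|<1,\ y=0\}$ of these boxes, and by $T_r$ its subset $\{|u|<r\}$. Every leaf meets $T_{1/2}$.

\subsection{The cohomological equation.}

A \emph{basic form of weight $k$} is a $(0,1)$-current $\tau$ on $X^*$ with values in $N^k$ which is written $m(u)\,d\bar u\otimes e^k$ in every flow box, where $m$ is a complex measure on the disc. It is \emph{admissible} if
\[
\int_{X^*}\frac{|\tau|}{\operatorname{dist}(\cdot,S)}<\infty,
\]
the distance being $1$ if $S$ is empty. Since $S$ has real codimension at least $4$, the function $1/\operatorname{dist}(\cdot,S)$ is integrable, so bounded forms are admissible. In weight one, we have $|d\bar u\otimes e|=|\omega|$. Hence $\tau$ is bounded as soon as all its coefficients $m$ are functions bounded by the same constant.

\begin{prop}\label{prop:key}
Any vector space of admissible basic forms of weight $k$ has a subspace of codimension at most $d_k$ whose elements are written $\tau=\db\xi$, where $\xi$ is a distribution section of $N^k$ on $X$ which is basic on $X^*$. In a flow box, the coefficient $f$ of $\xi$ is the sum of the Cauchy transform $\frac1{\pi u}*m$ and of a holomorphic function.
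\end{prop}

\begin{proof}
A basic form is $\db$-closed on $X^*$. Let $\chi_\epsilon$ be equal to $0$ on the $\epsilon$-neighborhood of $S$ and to $1$ outside the $2\epsilon$-neighborhood, with $|d\chi_\epsilon|\leq C/\epsilon$. By admissibility, $\db(\chi_\epsilon\tau)=\db\chi_\epsilon\wedge\tau$ tends to $0$. Therefore $\tau$, extended by zero, is $\db$-closed on $X$ and has a class in $H^1(X,N^k)$. On the subspace where this class vanishes, we choose a solution of $\db\xi=\tau$ depending linearly on $\tau$.

In a flow box, we have $\xi=fe^k$ with $f=\frac1{\pi u}*m+g(u,y)$ and $g$ holomorphic. The expression
\[
\partial f\wedge du\otimes e^{k+1}=\partial g\wedge du\otimes e^{k+1}
\]
is holomorphic and does not depend on the box. By Hartogs' theorem, it extends to an element of $H^0(X,\Omega^2_X\otimes N^{k+1})$. This element depends linearly on $\tau$, and it vanishes exactly when $\xi$ is basic.
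\end{proof}

When $\tau$ is bounded, the standard estimates for $\db$ give more. The section $\xi$ is continuous on $X$. Its coefficients $f$ are in $W^{1,2}$ and have modulus of continuity $C\epsilon\log(1/\epsilon)$. Finally, any section of $N^k$ on $X$ with bounded $\db$ satisfies the elliptic estimate
\begin{equation}\label{eq:elliptic}
\sup|\xi|\leq C\left(\|\db\xi\|_{L^{2n+1}}+\|\xi\|_{L^1}\right).
\end{equation}

\subsection{The form attached to a leaf.}

Let $L$ be a leaf without holonomy. Transporting a normal vector along $L$ gives a section $\sigma$ of $N|_L$, unique up to a constant factor. In a flow box, let $u=a_j$ be the plaques of $L$, and write $\sigma=s_je$ on the $j$-th one. We set
\[
\tau_L=\sum_j s_j^2\,\delta_{a_j}(u)\,d\bar u\otimes e.
\]
Under a change $u\mapsto\gamma(u)$, the Dirac mass gives the factor $|\gamma'|^2$ and $d\bar u\otimes e$ gives the factor $\gamma'/\overline{\gamma'}$. Their product is $(\gamma')^2$, so this expression does not depend on the box.

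\begin{defn}
The leaf $L$ is \emph{summable} if it has no holonomy and $\tau_L$ is an admissible basic form. In particular $\sum|s_j|^2<\infty$ in every flow box. A Borel subset of a transversal disc is \emph{wandering} if it meets each leaf at most once.
\end{defn}

\begin{lem}\label{lem:sum}
Almost every point of a wandering set $K$ lies on a summable leaf.
\end{lem}

\begin{proof}
We remove from $K$ the countably many points whose leaf has holonomy. Let $z$ be the coordinate on the disc containing $K$. On the leaf $L_z$, we normalize $\sigma$ by the value $\partial/\partial z$ at $z$. In a flow box, the saturation of $K$ is a \emph{disjoint} countable union of sets $\{u\in\gamma_j(K_j)\}$, where the $\gamma_j$ are injective holonomy maps and the $K_j\subset K$ are Borel sets. For $z\in K_j$, the corresponding plaque of $L_z$ has $a_j=\gamma_j(z)$ and $s_j=\gamma_j'(z)$.

Since $|\gamma_j'|^2$ is the Jacobian of $\gamma_j$, the integral over $z\in K$ of the measures $|\tau_{L_z}|$ is the restriction of $|\omega|\,d\mathrm{vol}$ to the saturation of $K$. Hence
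\[
\int_K\left(\int_{X^*}\frac{|\tau_{L_z}|}{\operatorname{dist}(\cdot,S)}\right)d^2z\leq\int_X\frac{|\omega|}{\operatorname{dist}(\cdot,S)}\,d\mathrm{vol}<\infty.\qedhere
\]
\end{proof}

\begin{rem}\label{rem:key}
\emph{Key remark.} Let $A$ be a Borel subset of a transversal disc, and let $O$ run through a countable basis of open sets of the disc. The points of $A\cap O$ whose leaf meets $A\cap O$ only once form a wandering set. These sets cover the points $z$ which are isolated in $L_z\cap A$. So almost every such point lies on a summable leaf, although this leaf may have infinite volume. In particular, almost every point of a transversal disc contained in $\Omega$ lies on a summable leaf.
\end{rem}

\section{First integrals and recurrence.}

The forms $\tau_L$ play the part of the invariant hypersurfaces in the theorem of Jouanolou.

\begin{prop}\label{prop:mero}
Let $V\subset X^*$ be a connected open set. Let $\mathcal L$ be an infinite family of summable leaves which meet $V$ and are closed in $V$.
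\begin{enumerate}
\item For all but finitely many $L\in\mathcal L$ and for any leaf $L'\neq L$, there is a basic section of $N$, meromorphic on $V$, with a pole along $L\cap V$ and no pole along $L'\cap V$.
\item There is a non constant meromorphic function on $V$ which is constant on the intersection of $V$ with any leaf. Consequently $V\subset\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal A$ be the span of the independent forms $\tau_L$, $L\in\mathcal L$, and let $\mathcal A_0$ be the subspace given by Proposition \ref{prop:key}. Take $\sum\lambda_L\tau_L\in\mathcal A_0$. In a small flow box contained in $V$, its coefficient is a finite combination of Dirac masses. So the solution $\xi$ is meromorphic on $V$, and its poles are exactly the leaves with $\lambda_L\neq0$.

For a finite subset $\Phi\subset\mathcal L$, let $W_\Phi$ be the span of the $\tau_L$, $L\notin\Phi$, in the finite dimensional space $\mathcal A/\mathcal A_0$. Choose $\Phi$ with $W_\Phi$ minimal. If $L\notin\Phi$, then $\tau_L$ is congruent to a combination of forms attached to leaves other than $L$ and $L'$. This proves (1).

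Two disjoint families of $d_1+1$ leaves of $\mathcal L$ give two solutions $\xi$ and $\xi'$ with non empty disjoint polar sets. Their ratio is a non constant meromorphic function on $V$. Since $\xi$ and $\xi'$ are basic on the whole of $X^*$, the ratio is invariant under all the holonomy germs between points of $V$, even those defined by paths leaving $V$. Thus each leaf meets $V$ inside one level. These levels are discrete in the transversal discs, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
The leaves which are closed in $V$ cut some transversal disc contained in $V\setminus S$ along a set which is not null. By Remark \ref{rem:key}, applied to the whole disc, infinitely many of them are summable. We apply Proposition \ref{prop:mero} to the connected set $V\setminus S$. The first integral extends across $S$ by Levi's theorem.
\end{proof}

\begin{lem}\label{lem:vanish}
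Let $\xi$ be a continuous basic section of $N$ on $X^*$, and let $x$ be a point with $\xi(x)\neq0$. If every neighborhood of $x$ meets infinitely many summable leaves, then $x\in\Omega$. In particular, $\xi$ vanishes on $\partial\Omega\cap X^*$.
\end{lem}

\begin{proof}
Let $V$ be a flow box around $x$ in which the coefficient $f$ of $\xi$ is bounded away from $0$. For a summable leaf $L$ meeting $V$, we can take $\sigma=\xi|_L$, so that $s_j=f(a_j)$. Since $\sum|s_j|^2$ converges, $L$ has finitely many plaques in $V$. Proposition \ref{prop:mero} gives $V\subset\Omega$. The last assertion follows from Remark \ref{rem:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
By the covering argument of Remark \ref{rem:key}, it is enough to prove that a wandering set $K\subset\Lambda$ is null. Suppose that it is not. We may assume that its leaves have no holonomy.

Any $b\in L^\infty(K)$ defines a bounded basic form of weight one. Its coefficient is $m(\gamma(z))=b(z)\gamma'(z)/\overline{\gamma'(z)}$ for $z\in K$ and $\gamma$ a holonomy map, and it is zero outside the saturation of $K$. Since $L^\infty(K)$ has infinite dimension, one of these forms, with $b\neq0$, is equal to $\db\xi$ with $\xi$ basic and continuous.

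The derivatives of a $W^{1,2}$ function vanish almost everywhere on its zero set. Hence $\xi\neq0$ on a subset of $K$ of positive measure. Let $x$ be a density point of this subset which belongs to it. By Lemmas \ref{lem:sum} and \ref{lem:vanish}, $x$ belongs to $\Omega$, a contradiction.
\end{proof}

\section{The leaf space of a component.}

Let $U$ be a connected component of $\Omega$. It is saturated.

\subsection{Construction of the first integral.}

We use the classical construction of the Riemann surface of a family of analytic functions, see \cite{Roy}.

\begin{lem}\label{lem:B}
There is a connected Riemann surface $B$ and a surjective holomorphic first integral $h:U\to B$, non constant on every transversal disc, almost every fiber of which is a single leaf.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the field of basic meromorphic functions on $U$. By Remark \ref{rem:key} and Proposition \ref{prop:mero}, it is not reduced to $\C$. Its elements depend locally on one variable, so they have a value in $\PP^1$ at every point. Let $B$ be the quotient of $U$ obtained by identifying the points at which all the elements of $\mathcal K$ take the same values, and let $h$ be the projection.

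For $x\in U$, choose $t\in\mathcal K$ vanishing at $x$ to the least possible positive order $m$. Take a transversal disc with a coordinate such that $t=u^m$. The orders at $x$ of the elements of $\mathcal K$ are multiples of $m$. Subtracting successively multiples of powers of $t$, we see that each element of $\mathcal K$ has a Laurent expansion in $t$. By analytic continuation, it is a meromorphic function of $t$ on the whole disc.

The choice of $t$ and these expansions depend only on the values taken at $x$ by the elements of $\mathcal K$, that is, on $h(x)$. Therefore $t$ is a chart of $B$ at $h(x)$, and these charts are compatible. The functions of $\mathcal K$ separate the points of $B$, so $B$ is Hausdorff.

Fix a non zero basic section $\xi'$ of $N$, meromorphic on $U$. Apply Proposition \ref{prop:mero} to the family of all the summable leaves of $U$. Call a leaf \emph{bad} if it is not summable, if it is a zero or a pole of $\xi'$, or if it is one of the exceptions in item (1). The bad leaves have a null image in $B$. Suppose that a fiber contains no bad leaf and contains two leaves $L\neq L'$. Item (1) gives a section $\xi$ such that $\xi/\xi'\in\mathcal K$ is infinite on $L$ and finite on $L'$. This contradicts the definition of $B$.
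\end{proof}

Let $t$ be a coordinate on $B$ and let $h'$ be the derivative of $t\circ h$ with respect to $u$. Outside the critical points, the sections of $TB^k$ and the $(0,1)$-forms with values in $TB^k$ pull back to basic objects, by the rule $h^*\partial_t=e/h'$.

Conversely, let $\xi=fe^k$ be a continuous basic section on $U$. Then $(h')^kf$ is constant on the leaves, hence on a dense set of fibers. Since $h$ is open, it is constant on all the fibers. It defines a continuous section $h_*\xi$ of $TB^k$. If $\db\xi=h^*\mu$ with $\mu$ smooth, then $\db h_*\xi=\mu$, because isolated points are removable for continuous solutions.

Suppose that $k=1$ and that $h=u^m$ with $m\geq2$ near some point. The invariance of $u^{m-1}f(u)$ under the rotation of order $m$ gives $f(0)=0$. Therefore the set $\{\xi\neq0\}\cap U$ is the preimage of $\{h_*\xi\neq0\}$, and it contains no critical point of $h$.

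\subsection{Finite type.}

Let $\mathcal E$ be the space of continuous basic sections of $N$ on $X$ with bounded $\db$. By Lemma \ref{lem:vanish}, they vanish on $\partial U\cap X^*$.

\begin{lem}\label{lem:lift}
Let $\xi\in\mathcal E$ and $v=h_*\xi$. Consider a path $[0,\ell)\to\{v\neq0\}$, $\ell<\infty$, parametrized by arc length for the metric $|dt|/|v|$. Any lift of its origin to $T$ extends to a lift of the path which converges to a point of $T\cap U$ where $\xi\neq0$, unless it leaves every compact subset of $T$. Moreover, the metric $|dt|/|v|$ is complete on $\{v\neq0\}$.
\end{lem}

\begin{proof}
Let $f$ be the coefficient of $\xi$ on $T$. A lift has speed $|f|$, which is bounded. So it converges in $\overline T$ at the end of its maximal interval of definition.

Let $\delta$ be the minimum of $1/4$ and of the distance to the zero set of $f$. The modulus of continuity of $f$ gives $|f|\leq C\delta\log(1/\delta)$. Hence $\log\log(1/\delta)$ is Lipschitz along the lift, and $f$ does not vanish at the limit point. If this point is in $T$, it is not on $\partial U$, so it lies in $U$ and $h$ is locally injective there. This proves the first assertion.

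If the lift starts in $T_{1/2}$ and $\ell\sup|f|<1/4$, it stays in $T_{3/4}$. Since $h(T_{1/2}\cap U)=B$, this applies to the tail of any path of finite length. Such a path therefore converges in $\{v\neq0\}$.
\end{proof}

Let us recall a theorem of Huber \cite{Hub}: \emph{a connected Riemann surface carrying a complete conformal metric whose curvature has compact support is biholomorphic to a compact Riemann surface minus finitely many points.}

\begin{prop}\label{prop:type}
The surface $B$ is the complement of a finite set in a compact Riemann surface $\overline B$. There are $\xi_1,\xi_2\in\mathcal E$ such that, with $v_i=h_*\xi_i$, the set
\[
P=(\overline B\setminus B)\cup\{v_1=v_2=0\}
\]
is finite. On a punctured neighborhood of each point of $P$, one of the $v_i$ is holomorphic and does not vanish.
\end{prop}

\begin{proof}
\textbf{Step 1 -} Let $\Delta'\Subset\Delta$ be two concentric closed coordinate discs in $B$. For $\varphi$ smooth with support in the interior of $\Delta'$, the form $h^*(\varphi\,d\bar t\otimes\partial_t)$, extended by zero outside $U$, is basic and bounded. For $\varphi$ in a subspace of finite codimension, it is equal to $\db\xi$ with $\xi\in\mathcal E$.

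The moments $\int\varphi\,t^j$, $j\geq0$, are independent linear forms. So we can choose $\varphi$ in this subspace with a non zero moment. By Stokes' formula, the vector field $v=h_*\xi$, which is holomorphic on the connected set $B\setminus\Delta'$, does not vanish identically there. Adjusting the radius of $\Delta$, we may suppose that $v$ has no zero on $\partial\Delta$.

\textbf{Step 2 -} Let $Z$ be the set of zeros of $v$ outside $\Delta$. It is closed and discrete in $B$. We endow $B\setminus Z$ with a smooth conformal metric equal to $|dt|/|v|$ outside $\Delta$. This metric is flat outside $\Delta$, and it is complete by Lemma \ref{lem:lift}. By Huber's theorem, $B\setminus Z$ is a compact surface minus finitely many points. The points of $Z$ are among these punctures. So $Z$ is finite and $B$ is of finite type.

Applying this construction to two disjoint discs gives $\xi_1$ and $\xi_2$.
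\end{proof}

The critical values of $h$ lie in $P$. Moreover, subdividing the paths and using Lemma \ref{lem:lift}, we obtain the following \emph{lifting property}: a compact smooth path in $\overline B\setminus P$ can be lifted from any point of $T$ above its origin, as long as the lift stays in a compact subset of $T$.

\section{The number of components.}

Forms of weight one do not detect the components for which $\overline B\setminus P$ is a sphere with three punctures. As in \cite{Bers}, we pass to higher weights. This requires a description of the bounded sections near $P$.

\subsection{The marked points.}

Let $p\in P$ and let $c$ be a coordinate of $\overline B$ centered at $p$. We write $\Delta_\rho=\{|c|<\rho\}$, $\Delta_\rho^*=\Delta_\rho\setminus\{p\}$, $c=e^{-t}$ and $E=c\,\partial_c=-\partial_t$.

\begin{lem}\label{lem:E}
The supremum of $|h^*E|$ on $h^{-1}(\Delta^*_\rho)$ tends to $0$ with $\rho$.
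\end{lem}

\begin{proof}
Fix a smooth function $\chi$ with support in $(-1,1)$ and $\chi(0)=1$. For $x$ large, we set
\[
\zeta_x=h^*\bigl(\chi(\operatorname{Re}t-x)E\bigr),
\]
extended by zero to $X^*$. By Proposition \ref{prop:type}, we have $\zeta_x=(\psi\circ h)\,\xi_i$ on $U$, for some $i$ and some smooth function $\psi$ with compact support in a punctured disc. Thus $\zeta_x$ is bounded, and it is continuous on $X^*$.

In a flow box, let $f$ be the coefficient of $\xi_i$. The derivatives of the coefficient of $\zeta_x$ are square integrable on $U$, because $f\in W^{1,2}$ and $h'f=v_i\circ h$ is bounded on the support of $\psi\circ h$. Being continuous and zero outside $U$, this coefficient is in $W^{1,2}$. So the identity
\[
\db\zeta_x=h^*\bigl(\db\chi(\operatorname{Re}t-x)\otimes E\bigr)
\]
holds for distributions on $X^*$. Using the cut-off functions $\chi_\epsilon$, we see that it holds on $X$. The right hand side is bounded \emph{independently of $x$}.

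Let $\theta_x$ be the volume of $h^{-1}(\Delta^*_{e^{1-x}})$. It tends to $0$ as $x\to\infty$, and \eqref{eq:elliptic} gives
\[
\sup|\zeta_x|\leq C\theta_x^{1/(2n+1)}+C\theta_x\sup|\zeta_x|.
\]
Hence $\sup|\zeta_x|\to0$. Since $\zeta_x=h^*E$ above the circle $\operatorname{Re}t=x$, the lemma follows.
\end{proof}

\begin{defn}
The point $p$ is \emph{tame} if there is $\rho>0$ with the following property. Every point of $T_{1/2}$ above $\Delta_\rho^*$ lies in the image of a univalent map
\[
\lambda:\{|s|<\rho^{1/m}\}\to T\cap U\qquad\text{with}\qquad c\circ h\circ\lambda(s)=s^m,
\]
and the integers $m$ which occur are bounded. We then fix such a $\rho$ and denote by $\nu(p)$ the largest $m$. If $p\in P$ is not tame, we set $\nu(p)=\infty$. Outside $P$, we set $\nu=1$.
\end{defn}

The images of these maps $\lambda$ are connected components of $T\cap h^{-1}(\Delta_\rho)$. When $p$ is tame, they also contain the points of $T_{1/2}$ above $p$.

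\begin{prop}\label{prop:order}
Let $w$ be a holomorphic section of $TB^k$ on a punctured neighborhood of $p$. Suppose that $h^*w$ is bounded on the part of $T$ above this neighborhood. Then $w$ is holomorphic at $p$ and vanishes there to order at least $k(1-1/\nu(p))$.
\end{prop}

\begin{proof}
If $p$ is tame, consider a disc with $m=\nu(p)$. There, the coefficient of $w$ is $O(|s|^{k(m-1)})$, which is the assertion. In general, we write $w=gE^k$. It is enough to prove that $p$ is tame when $g$ is not holomorphic at $p$.

We call \emph{branch} a local holomorphic map $\lambda$ with values in $T$ such that $c\circ h\circ\lambda(t)=e^{-t}$. Its derivative $\lambda'$ is the coefficient of $-h^*E$. Thus $|\lambda'|^k|g|\leq C$.

\textbf{Step 1 -} A Laurent coefficient of $g$ of negative index is not zero. So there is $a>0$ such that, for $x$ large, the maximum of $|g|$ on the circle $\operatorname{Re}t=x$ is at least $ae^x$.

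Let $\lambda$ be a branch with $\lambda(t)\in T_{3/4}$ and $x=\operatorname{Re}t$ large. By Lemma \ref{lem:E} and the lifting property, $\lambda$ extends to the disc of radius $10$ centered at $t$, with $0<|\lambda'|<1/100$. At some point at distance at most $\pi$ from $t$, we have $|\lambda'|\leq Ce^{-x/k}$. We apply Harnack's inequality to the positive harmonic function $-\log|\lambda'|$. Since $\frac{10-\pi}{10+\pi}>\frac12$, we get
\begin{equation}\label{eq:decay}
|\lambda'(t)|\leq Ce^{-x/2k}\qquad\text{whenever }\lambda(t)\in T_{3/4}.
\end{equation}

\textbf{Step 2 -} Choose $x_0$ such that \eqref{eq:decay} holds for $x>x_0$, and such that the integral of its right hand side over $(x_0,\infty)$ is less than $1/16$. Let $H=\{\operatorname{Re}t>x_0\}$, and let $\lambda$ be a branch with $\lambda(t_0)\in T_{1/2}$ for some $t_0\in H$.

We first continue $\lambda$ horizontally to the right of $t_0$. We then continue it along a vertical segment of any prescribed length, placed so far to the right that its lift has length less than $1/16$. Finally, we continue it along the horizontal half-lines of $H$ which meet this segment. By \eqref{eq:decay}, the lifts move by less than $3/16$, so they stay in $T_{3/4}$ and the lifting property applies. Therefore $\lambda$ extends to a holomorphic map $H\to T_{3/4}$.

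\textbf{Step 3 -} By Koebe's distortion theorem, a univalent function on $H$ satisfies $|\lambda'(x)|\geq a'x^{-3}$ for large real $x$, with $a'>0$. In view of \eqref{eq:decay}, $\lambda$ is not injective. If $\lambda(t)=\lambda(t')$, then $t'-t\in2\pi i\mathbb Z$, and $t'-t$ is a period of $\lambda$ because $h$ is locally injective at $\lambda(t)$.

Let $2\pi im$ generate the periods, with $m\geq1$. Then $\lambda$ is a bounded injective function of $s=e^{-t/m}$, and it extends to a univalent function at $s=0$. In particular $|\lambda'(t)|$ is comparable to $e^{-x/m}$ for large $x$, and \eqref{eq:decay} gives $m\leq2k$.

Each leaf meets the image of this disc in at most $m+1$ points. So its center belongs to $\Omega$, hence to $U$. This shows that $p$ is tame, with $\rho=e^{-x_0}$.
\end{proof}

The converse relies on Rad\'o's theorem: \emph{a continuous function on a disc which is holomorphic outside its zero set is holomorphic.} A similar use of this theorem appears in \cite[\S2.2]{Geh}.

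\begin{lem}\label{lem:rado}
Suppose that, for some $k\geq1$, a non zero holomorphic section $w$ of $T\overline B^k$ vanishes at every point $p$ to order at least $k(1-1/\nu(p))$. Then $U$ is dense in $X$.
\end{lem}

\begin{proof}
The orders of vanishing ensure that $h^*w$ is holomorphic on $T_{1/2}\cap U$. Let $u_j$ be a sequence of this set converging to a point $u_\infty\in T_{1/2}\setminus U$. We claim that $h^*w(u_j)\to0$. We may suppose that $h(u_j)$ converges to some $p\in\overline B$.
\begin{enumerate}
\item If $p\notin P$, then $|h^*w(u_j)|\leq C|\xi_i(u_j)|^k$ for some $i$, and $\xi_i(u_\infty)=0$.
\item If $\nu(p)=\infty$, then $|h^*w(u_j)|\leq C|h^*E(u_j)|^k$. This is zero if $h(u_j)=p$, and Lemma \ref{lem:E} applies otherwise.
\item If $p$ is tame, we write $u_j=\lambda_j(s_j)$ with $s_j\to0$. After extraction, the $\lambda_j$ have the same $m\leq\nu(p)$ and converge to a holomorphic map sending $0$ to $u_\infty$. They all omit $u_\infty$, so the limit is constant by Hurwitz's theorem. Hence $|h^*w(u_j)|\leq C|\lambda_j'(s_j)|^k\to0$.
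\end{enumerate}
By Rad\'o's theorem, $h^*w$ extended by zero is holomorphic on $T_{1/2}$. This extension is invariant under holonomy and $T_{1/2}$ meets every leaf, so it is holomorphic on the connected manifold $X^*$. It is not zero and it vanishes outside $U$. Therefore $U$ is dense.
\end{proof}

\subsection{Counting the components.}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
In view of Lemma \ref{lem:B} and Proposition \ref{prop:type}, it remains to bound the number of components. To a component $U$ we associate the number
\[
\kappa(U)=2g(\overline B)-2+\sum_{p\in P}\left(1-\frac1{\nu(p)}\right).
\]

\textbf{Step 1 -} Suppose that $\kappa(U)\leq0$ for some component. If $\overline B$ has genus one, then $\nu=1$ everywhere, and we take for $w$ a non zero holomorphic vector field. If $\overline B=\PP^1$, we take $k$ divisible by all the finite values of $\nu$. The line bundle $T\overline B^k\bigl(-\sum k(1-1/\nu(p))p\bigr)$ has degree $-k\kappa(U)\geq0$, so it has a non zero section. In both cases, Lemma \ref{lem:rado} shows that $U$ is the only component.

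\textbf{Step 2 -} Suppose that $\kappa(U)>0$ for every component. By the classical inequality for the signatures of hyperbolic orbifolds, $\kappa(U)\geq1/42$. Set $k=84$ and $D=\sum\lceil k(1-1/\nu(p))\rceil\,p$. The line bundle $K_{\overline B}^{k+1}(D)$ has degree at least
\[
2g(\overline B)-2+k\kappa(U)\geq2g(\overline B),
\]
so it has a non zero section $q_U$.

Choose a smooth $(0,1)$-form $\mu_U$ with values in $TB^k$ such that $\int q_U\,\mu_U\neq0$, with support in a small disc of $\overline B\setminus P$ on which one of the $v_i$ does not vanish. The form $h^*\mu_U$, extended by zero, is the product of $\xi_i^{k-1}$ and of a bounded basic form of weight one. Thus it is bounded.

If there are more than $d_{84}$ components, Proposition \ref{prop:key} gives a non trivial finite combination
\[
\sum_U a_U\,h^*\mu_U=\db\xi,
\]
with $\xi$ basic and continuous on $X$. Take a component with $a_U\neq0$. The section $w=h_*\xi$ is smooth on $B$ and satisfies $\db w=a_U\mu_U$. By Proposition \ref{prop:order}, it extends holomorphically to the points of $P$ and vanishes there along $D$. Therefore $q_Uw$ is a smooth $(1,0)$-form on $\overline B$. Stokes' formula gives $a_U\int q_U\,\mu_U=0$, a contradiction.
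\end{proof}

\begin{rem}
For a foliation of degree $d$ of $\PP^2$, we have $N=\mathcal O(d+2)$ and $d_k=\binom{(k+1)(d+2)-1}{2}$. So the number of components of $\Omega$ is at most $\binom{85d+169}{2}$, whatever the singularities. We do not claim that this bound is sharp.
\end{rem}

\section{Foliations with algebraic limit set.}

\subsection{The target of the first integral.}

We come back to the problem of \cite{CLS}.

\begin{cor}
Let $D$ be a hypersurface of $X$. The following properties are equivalent:
\begin{enumerate}
\item the limit set $\Lambda$ is contained in $D$;
\item the union of the leaves which are closed in $X\setminus D$ is not of measure zero;
\item every leaf is closed in $X\setminus D$, and $\F$ has a non constant meromorphic first integral on $X\setminus D$.
\end{enumerate}
If they hold, $\Omega$ is connected. Moreover, either $\Lambda$ is empty and $\F$ has a non constant meromorphic first integral on $X$, or the surface $B$ is $\PP^1$, $\C$, $\C^*$ or an elliptic curve.
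\end{cor}

\begin{proof}
The implications $(3)\Rightarrow(1)\Rightarrow(2)$ follow from the definitions, and $(2)\Rightarrow(3)$ is Theorem \ref{thm:closed}. The set $\Omega$ is connected since it contains the dense connected set $X^*\setminus D$. If $\Lambda$ is empty, we apply Theorem \ref{thm:closed} to $V=X$.

Otherwise, let $x\in\Lambda$. Since $\Lambda$ is a union of plaques contained in $D$, the point $x$ is isolated in the intersection of $\Lambda$ with a transversal disc. If $B$ is not in the above list, it is hyperbolic. By the big Picard theorem, the restriction of $h$ to the punctured disc then extends to a holomorphic map with values in $\overline B$. Hence all the leaves are closed near $x$, which contradicts $x\in\Lambda$.
\end{proof}

One cannot expect the first integral to be of Darboux type, or even Liouvillian. For instance, let $\phi_1,\phi_2$ be independent solutions of the Airy equation $\phi''=x\phi$. The Riccati equation $y'=y^2-x$ has the first integral
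\[
\frac{\phi_1'(x)+y\phi_1(x)}{\phi_2'(x)+y\phi_2(x)},
\]
which is meromorphic on $\C^2$, and it is classical that it has no Liouvillian one.

\subsection{Toward a classification.}

Under their additional hypotheses, the authors of \cite{CLS} obtain more than a first integral: the foliation is a rational pull-back of a linear one. The example above shows that this fails in general. It remains natural to expect that a foliation of a projective manifold with algebraic limit set is transversely projective. We do not prove this. The candidate for the projective structure is the Schwarzian derivative of $h$, and one would have to control its poles along the transcendental leaves which lie above the finitely many critical values of $h$.

\end{document}
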